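\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\wt}{\operatorname{wt}}

\title{Almost all graphs are determined by their generalized spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a uniformly random graph on $n$ vertices. We prove that, with probability at least $1-2^{-n^{1/14}}$, the adjacency spectra of $G$ and of its complement determine $G$ up to isomorphism. This settles the generalized-spectrum form of Haemers' conjecture.

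The same holds with the complement replaced by a single vertex-deleted subgraph. Likewise, a random symmetric sign matrix is almost always determined, up to conjugation by a signed permutation, by its spectrum and that of one principal submatrix. It also follows that graphs on $n$ vertices have at least $2^{n^2/4-O(n\log n)}$ different spectra.

The proof controls the kernels of $A-\lambda I$, where $A$ is the adjacency matrix, over all finite fields at once. It combines a Littlewood--Offord type structure theorem in finite abelian groups with a sieve for large primes based on Seidel switching.
\end{abstract}

\section{Introduction}\label{s:intro}

Let $A$ be a large random matrix with discrete entries. The singularity problem asks how often the constant term of the characteristic polynomial of $A$ vanishes. For independent signs, the exponential bounds of Kahn, Koml\'os and Szemer\'edi \cite{KKS}, Tao and Vu \cite{TV}, and Bourgain, Vu and Wood \cite{BVW} were followed by the sharp rate \cite{Tik} and the sharp asymptotic \cite{HSW}. For symmetric sign matrices, an exponential bound is proved in \cite{CJMS} and the sharp rate in \cite{OAI}. This paper concerns the whole characteristic polynomial, and asks how much of the matrix it determines.

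The best known question of this kind is the following.

\begin{conjecture}[Haemers; see \cite{vDH,Hae}]\label{c:haemers}
Almost all graphs are determined up to isomorphism by the spectrum of their adjacency matrix.
\end{conjecture}

Vu has made the analogous conjecture for symmetric sign matrices (see \cite{Vu}). The \emph{generalized spectrum} of a graph is the pair formed by its spectrum and the spectrum of its complement. Much of the work on Conjecture~\ref{c:haemers}, beginning with Wang and Xu \cite{WX}, has been directed at the following weaker form.

\begin{conjecture}\label{c:wang}
Almost all graphs are determined up to isomorphism by their generalized spectrum.
\end{conjecture}

Let $\one$ be the all-ones vector and let $W=[\one,A\one,\dots,A^{n-1}\one]$ be the walk matrix. Wang \cite{Wang} proved that a graph is determined by its generalized spectrum if $2^{-\lfloor n/2\rfloor}\det W$ is odd and square-free. Criteria of this type are expected to hold with a limiting probability strictly between $0$ and $1$; see Lvov and Van Werde \cite{LVW} for precise predictions. O'Rourke and Touri \cite{OT} proved that $\det W\ne0$ for almost all graphs. Wang and Zhao \cite{WZ} showed that almost no graph has a cospectral mate obtained from a rational orthogonal matrix with a fixed denominator. Koval and Kwan \cite{KK} constructed $e^{cn}$ graphs determined by their spectrum. We are not aware of an earlier proof that even a positive proportion of graphs is determined by its generalized spectrum.

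We prove Conjecture~\ref{c:wang}. Throughout the paper, $n$ is sufficiently large.

\begin{theorem}\label{t:dgs}
Let $G$ be a uniformly random graph on $n$ labelled vertices. With probability at least $1-2^{-n^{1/14}}$, every graph with the same generalized spectrum as $G$ is isomorphic to $G$.
\end{theorem}

Our general theorem (Theorem~\ref{t:main}) also allows the second spectrum to be that of a principal submatrix.

\begin{theorem}\label{t:two}
Each of the following holds with probability at least $1-2^{-n^{1/14}}$.
\begin{enumerate}
\item[(a)] Let $G$ be a uniformly random graph on $n+1$ vertices, and let $v$ be a fixed vertex. If a graph $G'$ is cospectral with $G$, and $G'-v'$ is cospectral with $G-v$ for some vertex $v'$, then $G'$ is isomorphic to $G$.
\item[(b)] Let $M$ be a uniformly random symmetric $\pm1$ matrix of order $n+1$. Suppose that $M'$ is a symmetric $\pm1$ matrix cospectral with $M$, and that the leading $n$ by $n$ blocks of $M$ and $M'$ are cospectral. Then $M'=P^TMP$ for a signed permutation matrix $P$.
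\end{enumerate}
\end{theorem}

Part (a) is a spectral counterpart of Bollob\'as' theorem \cite{Bol} that almost every graph can be reconstructed from three vertex-deleted subgraphs. Theorem~\ref{t:dgs} also has consequences for a single spectrum. Write $J=\one\one^T$.

\begin{corollary}\label{c:single}
\begin{enumerate}
\item[(a)] For every irrational $y$, almost all graphs are determined up to isomorphism by the spectrum of $A+yJ$.
\item[(b)] Graphs on $n$ vertices have at least $2^{n^2/4-O(n\log n)}$ different adjacency spectra.
\end{enumerate}
\end{corollary}

\begin{remark}[What is not proved]
We do not prove Conjecture~\ref{c:haemers}. The second spectrum makes the conjugating orthogonal matrix rational, and it also supplies the extra condition used in our sieve. The failure probability in Theorem~\ref{t:dgs} is presumably far from optimal. Godsil--McKay switching gives a lower bound of order $n^42^{-n}$ \cite{HS}.
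\end{remark}

We now describe the method. By an argument of Johnson and Newman \cite{JN} and Wang and Xu \cite{WX}, a second graph with the same generalized spectrum gives a rational orthogonal matrix $Q$. Modulo an odd prime $p$ dividing a denominator of $Q$, the matrix $A$ has an eigenvector $v$ with $v\cdot v=0$ and $v\cdot\one=0$. The main difficulty is that $p$ may be as large as $n^{cn^2}$. This exceeds the number of graphs, so no equidistribution theorem modulo $p$ can apply.

To get around this, we note that $v$ is also an eigenvector of the sign matrix $S=J-2A$. The law of $S$ and the condition $v\cdot v=0$ are unchanged under conjugation by a diagonal sign matrix, while $\one$ becomes a random sign vector independent of $S$. The condition $v\cdot v=0$ forces $p$ to divide the discriminant of the characteristic polynomial of $S$, which leaves only polynomially many candidates for $v$. A Littlewood--Offord estimate shows that the independent sign vector is orthogonal to none of them.

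Several ingredients have antecedents. Switching symmetry was used for controllability in \cite{OT}, and the link with discriminants is due to Wang and Yu \cite{WY}. Restricting large primes to the divisors of one integer is the idea of Ekedahl's sieve \cite{Ek}, used for random matrices by Nguyen and Wood \cite{NW}. Our first moment computations follow Wood \cite{Wood}; see also \cite{FJSS}. The structure theorem uses Hal\'asz's method \cite{Hal}, as do those of \cite{TV,BVW}. We exclude eigenvalues of low degree by a union bound, as in \cite[Section 3.5]{BVW} and \cite{OW}. All the estimates that we need are proved below.

Section~\ref{s:gen} states the general theorem, and Section~\ref{s:cor} derives the results above from it. Section~\ref{s:red} replaces the orthogonal matrix by a finite subgroup of a torus. In Section~\ref{s:proof} we prove the general theorem from four estimates for such subgroups. These are established in Sections~\ref{s:struct}--\ref{s:large} and the appendix.

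\section{The general theorem}\label{s:gen}

Fix any diagonal in $\{0,1\}^n$. From now on, $A$ is the random symmetric $n$ by $n$ matrix with this diagonal whose entries above the diagonal are independent and uniform on $\{0,1\}$. We put $S=J-2A$. All estimates are uniform in the diagonal. A vector $x$ is \emph{cyclic} for a matrix $H$ if $x,Hx,\dots,H^{n-1}x$ are linearly independent.

\begin{theorem}\label{t:main}
Let $x$ be either $\one$ or a uniformly random vector in $\{0,1\}^n$ independent of $A$. With probability at least $1-2^{-n^{1/14}}$, both of the following hold.
\begin{enumerate}
\item[(i)] The vector $x$ is cyclic for $A$.
\item[(ii)] Every rational orthogonal matrix $Q$ for which $Q^TAQ$ and $Q^Tx$ have integer entries is a signed permutation matrix.
\end{enumerate}
\end{theorem}

A subspace containing $\one$ is invariant under $J$. Hence $\one$ is cyclic for $A$ if and only if it is cyclic for $S$.

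We write $\T=\R/\Z$ and $e(t)=\exp(2\pi it)$, and $\|t\|$ is the distance from $t$ to the nearest integer. A character of a finite abelian group $\Gamma$ is a homomorphism $\Gamma\to\T$, and $\widehat\Gamma$ is the group of characters. We put
\[
\Gamma[2]=\{a\in\Gamma:2a=0\},\qquad
\wedge^2\Gamma=(\Gamma\otimes_\Z\Gamma)/\langle a\otimes a:a\in\Gamma\rangle .
\]
A vector $v$ over a field is \emph{isotropic} if $v\cdot v=\sum_i v_i^2=0$.

\section{Some corollaries of Theorem~\ref{t:main}}\label{s:cor}

We use the following standard observation \cite{JN,WX}.

\begin{lemma}\label{l:moments}
Let $H,H'$ be symmetric integer matrices of order $n$, and let $x,x'\in\Z^n$. Suppose that $x$ is cyclic for $H$ and that $x^TH^kx=x'^TH'^kx'$ for all $k\ge0$. Then there is a rational orthogonal matrix $Q$ with $Q^THQ=H'$ and $Q^Tx=x'$.
\end{lemma}

\begin{proof}
Let $W=[x,Hx,\dots,H^{n-1}x]$, and define $W'$ in the same way. Then $W^TW=W'^TW'$ and $W^THW=W'^TH'W'$. So $W'$ is invertible, and $Q=WW'^{-1}$ has the required properties.
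\end{proof}

The numbers $x^TH^kx$ are the coefficients of the expansion of $x^T(zI-H)^{-1}x$ at infinity.

\begin{proof}[Proof of Theorem~\ref{t:dgs}]
Take the zero diagonal and $x=\one$. The characteristic polynomial of the complement is
\[
\det\big((z+1)I+A\big)\Big(1-\one^T\big((z+1)I+A\big)^{-1}\one\Big).
\]
Thus knowing the generalized spectrum is equivalent to knowing $\det(zI-A)$ and $\one^T(zI-A)^{-1}\one$. Let $A'$ be the adjacency matrix of a graph with the same generalized spectrum. Lemma~\ref{l:moments} and Theorem~\ref{t:main} give a signed permutation matrix $Q$ with $Q^TAQ=A'$ and $Q^T\one=\one$. The last equation makes $Q$ a permutation matrix.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:two}]
For (a), let $A$ be the adjacency matrix of $G-v$, and let $x$ be the indicator vector of the neighbours of $v$. Define $A',x'$ in the same way from $G',v'$. The characteristic polynomial of $G$ is
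\[
\det(zI-A)\big(z-x^T(zI-A)^{-1}x\big).
\]
Lemma~\ref{l:moments} and Theorem~\ref{t:main} therefore give a signed permutation matrix $Q$ with $Q^TAQ=A'$ and $Q^Tx=x'$. All entries of $A,A',x,x'$ are nonnegative, so the signs can be removed from $Q$.

For (b), condition on the diagonal of $M$. After conjugating each of $M$ and $M'$ by a diagonal sign matrix, we may assume that
\[
M=\begin{pmatrix}S&\one\\ \one^T&m\end{pmatrix},\qquad
M'=\begin{pmatrix}S'&\one\\ \one^T&m'\end{pmatrix},
\]
where $S=J-2A$ has the law described in Section~\ref{s:gen}. The two spectra determine $z-m-\one^T(zI-S)^{-1}\one$. Hence $m=m'$, and Lemma~\ref{l:moments} gives $Q$ with $Q^TSQ=S'$ and $Q^T\one=\one$. Then $Q^TAQ=(J-S')/2$ is integral, so $Q$ is a permutation matrix by Theorem~\ref{t:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:single}]
We have
\[
\det(zI-A-yJ)=\det(zI-A)-y\,\one^T\operatorname{adj}(zI-A)\one .
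\]
For irrational $y$, this determines both integer polynomials on the right, and hence the generalized spectrum (compare \cite{vDHK}). This proves (a).

By Theorem~\ref{t:dgs}, there are at least $(1-o(1))2^{\binom n2}/n!$ different generalized spectra. Each is a pair of spectra of graphs on $n$ vertices, and taking a square root proves (b).
\end{proof}

\section{Rational orthogonal matrices: a reduction to finite groups}\label{s:red}

\begin{definition}[admissible]
A finite subgroup $\Theta\subset\T^n$ is \emph{admissible} for $(A,x)$ if
\begin{enumerate}
\item[(i)] $A\Theta\subset\Theta$;
\item[(ii)] $x\cdot\theta=0$ in $\T$ for every $\theta\in\Theta$;
\item[(iii)] the elements $\theta\in\Theta$ have lifts $\tilde\theta\in\R^n$ with $\tilde\theta\cdot\tilde\theta'\in\Z$ for all $\theta,\theta'\in\Theta$, equal or not.
\end{enumerate}
\end{definition}

An $A$-invariant subgroup of an admissible group is admissible.

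\begin{lemma}\label{l:Q}
Let $Q$ be a rational orthogonal matrix such that $Q^TAQ$ and $Q^Tx$ are integral. Then the subgroup $\Theta_Q\subset\T^n$ generated by the columns of $Q$ is admissible.
\end{lemma}

\begin{proof}
The group $\Theta_Q$ is the image of the lattice $L=Q\Z^n$, and it is finite because $Q$ is rational. Inner products of vectors of $L$ are integers. Moreover $AL=Q(Q^TAQ)\Z^n\subset L$ and $x=Q(Q^Tx)\in L$. Choose all lifts in $L$.
\end{proof}

For a finite subgroup $\Theta\subset\T^n$, let $\Gamma=\widehat\Theta$, and let $f_i\in\Gamma$ be the map $\theta\mapsto\theta_i$. We call $f=(f_1,\dots,f_n)\in\Gamma^n$ the \emph{coordinate vector} of $\Theta$. Its entries generate $\Gamma$, and
\begin{equation}\label{e:dual}
\Theta=\{(\chi(f_1),\dots,\chi(f_n)):\chi\in\widehat\Gamma\}.
\end{equation}
For $T\in\End\Gamma$ we write $Tf=(Tf_1,\dots,Tf_n)$.

\begin{lemma}\label{l:dual}
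If $\Theta$ is admissible, then for some $T\in\End\Gamma$ its coordinate vector satisfies
\begin{equation}\label{e:three}
Af=Tf,\qquad \sum_i x_if_i=0,\qquad \sum_i f_i\otimes f_i=0\ \text{ in }\Gamma\otimes\Gamma .
\end{equation}
\end{lemma}

\begin{proof}
Take $T$ to be the adjoint of the restriction of $A$ to $\Theta$. The first two equations then restate (i) and (ii).

For the third, write $\Theta=\bigoplus_k\langle\theta^{(k)}\rangle$, where $\theta^{(k)}$ has order $m_k$. Then $\Gamma=\bigoplus_k\Z/m_k\Z$, and the $k$-th component of $f_i$ is $m_k\tilde\theta^{(k)}_i$. The $(k,l)$ component of $\sum_i f_i\otimes f_i$ is $m_km_l\,\tilde\theta^{(k)}\cdot\tilde\theta^{(l)}$ modulo $\gcd(m_k,m_l)$. This is zero by (iii).
\end{proof}

\section{Proof of the main theorem (Theorem~\ref{t:main})}\label{s:proof}

Put
\[
\eta=\lfloor n^{1/13}\rfloor,\qquad \delta=1/100 .
\]

\begin{definition}[spread]
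A vector $f\in\Gamma^n$ is \emph{spread} if, for every nonzero $\chi\in\widehat\Gamma$, at least $\delta n$ indices $i$ satisfy $\|\chi(f_i)\|\ge1/4$.
\end{definition}

The first estimate will dispose of small admissible groups. It is also the main tool for medium and large ones.

\begin{theorem}[Structure Theorem]\label{t:struct}
With probability at least $1-2^{-n/5}$, the following holds. Let $\Gamma$ be an abelian group with $|\Gamma|\le2^{n^{1/4}}$, and let the entries of $f\in\Gamma^n$ generate $\Gamma$. If $Af=Tf+g\one$ for some $T\in\End\Gamma$ and $g\in\Gamma$, then $f$ is spread.
\end{theorem}

\begin{proposition}[The prime $2$]\label{p:two}
With probability $1-O(2^{-\eta})$, every admissible group satisfies $|\Theta[2]|\le2^\eta$.
\end{proposition}

\begin{proposition}[Medium groups]\label{p:medium}
With probability $1-O(2^{-\eta})$, no admissible group satisfies both $2^{8\eta}\le|\Theta|\le2^{9\eta}$ and $|\Theta[2]|\le2^\eta$.
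\end{proposition}

Call a nonzero admissible group \emph{simple} if it has no nonzero proper $A$-invariant subgroup.

\begin{proposition}[Large simple groups]\label{p:large}
With probability $1-O(n^52^{-\eta})$, the vector $x$ is cyclic for $A$, and every simple admissible group of odd order has order less than $2^\eta$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The four conclusions above hold together with probability $1-O(n^52^{-\eta})\ge1-2^{-n^{1/14}}$. Assume that they do. Then (i) holds. Let $Q$ be as in (ii), and put $\Theta=\Theta_Q$.

Regard $\Theta$ as a $\Z[z]$-module, with $z$ acting as $A$. A finite $\Z[z]$-module is the direct sum of its primary components, so each of its composition factors is isomorphic to a simple submodule. A simple submodule has odd order or lies in $\Theta[2]$. By Propositions~\ref{p:two} and~\ref{p:large}, every composition factor of $\Theta$ therefore has order at most $2^\eta$.

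If $|\Theta|\ge2^{8\eta}$, then some term of a composition series has order between $2^{8\eta}$ and $2^{9\eta}$. This contradicts Propositions~\ref{p:two} and~\ref{p:medium}. Hence $|\Theta|<2^{8\eta}$.

Now apply Theorem~\ref{t:struct} to the coordinate vector of $\Theta$. By \eqref{e:dual}, every nonzero $\theta\in\Theta$ has at least $\delta n$ coordinates with $\|\theta_i\|\ge1/4$. A column of $Q$ is a unit vector, so it has at most $16$ such coordinates. Thus every column of $Q$ is zero in $\T^n$. An orthogonal integer matrix is a signed permutation matrix.
\end{proof}

\section{Proof of the Structure Theorem (Theorem~\ref{t:struct})}\label{s:struct}

There are $2^{O(\sqrt n)}$ triples $(\Gamma,T,g)$. Fix one, and put $N=|\Gamma|$. We bound the sum of $\Pr(Af=Tf+g\one)$ over all $f$ that generate $\Gamma$ and are not spread.

For $U\subset\{1,\dots,n\}$, define
\[
\Phi_U(\chi)=\prod_{j\in U}|\cos\pi\chi(f_j)|,\qquad
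\rho_U=\frac1N\sum_{\chi\in\widehat\Gamma}\Phi_U(\chi).
\]
Then $1/N\le\rho_U\le1$. By Fourier inversion, a uniformly random subset sum of $(f_j)_{j\in U}$ takes each value with probability at most $\rho_U$. Condition on all entries of $A$ except those with exactly one index in $U$. The rows outside $U$ are then independent, and so
\begin{equation}\label{e:rows}
\Pr(Af=Tf+g\one)\le\rho_U^{\,n-|U|}.
\end{equation}

Let $\epsilon=n^{-1/4}$. For each $f$ we choose $U$ greedily. Start with the empty set, and add an index whenever doing so multiplies $\rho_U$ by at most $1-\epsilon$. The process stops with $|U|\le\epsilon^{-1}\ln N\le\sqrt n$. There are $2^{O(n^{3/4})}$ possibilities for $U$ and $(f_j)_{j\in U}$. Fix one, and write $\rho=\rho_U$ and $n'=n-|U|$.

Let $\nu$ be the probability measure on $\widehat\Gamma$ proportional to $\Phi_U$, and put
\[
|a|=\big(\E_{\chi\sim\nu}\|\chi(a)\|^2\big)^{1/2},\qquad
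B=\{a\in\Gamma:|a|\le\sqrt\epsilon\}.
\]
The function $|\cdot|$ is even and satisfies the triangle inequality. Since $1-|\cos\pi t|\ge\|t\|^2$, the stopping rule gives $f_i\in B$ for every $i\notin U$. By \eqref{e:rows}, the vectors $f$ with the given data contribute at most $(|B|\rho)^{n'}$.

Let $t=\lfloor\epsilon^{-1/4}\rfloor$, and let $tB$ be the $t$-fold sumset of $B$. Every $a\in tB$ has $|a|\le\epsilon^{1/4}$, so
\begin{equation}\label{e:near}
\E_{\chi\sim\nu}\cos2\pi\chi(a)\ge1-2\pi^2\sqrt\epsilon=1-o(1).
\end{equation}
On the other hand, Parseval's identity gives
\[
\sum_{a\in\Gamma}\big|\E_{\chi\sim\nu}\,e(\chi(a))\big|^2
=N\sum_\chi\nu(\chi)^2\le N\max_\chi\nu(\chi)=\frac1\rho .
\]
Therefore
\begin{equation}\label{e:tB}
|tB|\,\rho\le1+o(1).
\end{equation}
We consider three cases.

\medskip\noindent\emph{Case 1: $tB$ is not a subgroup.}
Then for every $j\le t$ there is an element $a_j$ whose word length with respect to $B$ is exactly $j$. The translates $a_j+B$ with $3\mid j$ and $0\le j\le t-1$ are disjoint subsets of $tB$. So $|tB|\ge t|B|/3$, and \eqref{e:tB} gives $|B|\rho=o(1)$.

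\medskip\noindent\emph{Case 2: $tB$ is a proper subgroup $\Gamma_0$.}
Let $\Gamma_0^\perp$ be its annihilator. Averaging \eqref{e:near} over $\Gamma_0$ gives $\nu(\Gamma_0^\perp)\ge1-o(1)$. Since $f$ generates $\Gamma$, some $f_j$ lies outside $\Gamma_0$, and necessarily $j\in U$. The average of $\cos^2\pi\chi(f_j)$ over $\chi\in\Gamma_0^\perp$ is $1/2$. By Cauchy--Schwarz,
\[
N\rho\le(1+o(1))\sum_{\chi\in\Gamma_0^\perp}|\cos\pi\chi(f_j)|
\le(1+o(1))\frac{N}{\sqrt2\,|\Gamma_0|}.
\]
Hence $|B|\rho\le|\Gamma_0|\rho\le3/4$.

\medskip\noindent\emph{Case 3: $tB=\Gamma$.}
Now \eqref{e:tB} gives $N\rho\le1+o(1)$, and we use the assumption that $f$ is not spread. For nonzero $\chi$ and uniform $a\in\Gamma$, we have $\Pr(\|\chi(a)\|<1/4)\le3/4$. So the proportion of $(f_i)_{i\notin U}\in\Gamma^{n'}$ for which $f$ is not spread is at most
\[
N\sum_{j\le\delta n}\binom nj\Big(\frac34\Big)^{n'-\delta n}\le2^{-n/4}.
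\]
By \eqref{e:rows}, the contribution is at most $(N\rho)^{n'}2^{-n/4}$.

\medskip
In each case the contribution is at most $2^{-n/4+o(n)}$. Summing over the $2^{o(n)}$ choices made above completes the proof.\qed

\section{Fourier analysis for spread vectors}\label{s:fourier}

\subsection{The distribution of $Af$}

Let $\kappa(\Gamma)$ be the number of biadditive maps $b:\Gamma\times\Gamma\to\T$ with $b(a,a')=-b(a',a)$. If $\Gamma=\bigoplus_k\Z/m_k\Z$, then
\begin{equation}\label{e:sizes}
|{\wedge^2\Gamma}|=\prod_{k<l}\gcd(m_k,m_l),\qquad
|\Gamma\otimes\Gamma|=|\Gamma|\,|{\wedge^2\Gamma}|^2,\qquad
\kappa(\Gamma)=|{\wedge^2\Gamma}|\,|\Gamma[2]| .
\end{equation}
Also, $|\Gamma\otimes\Gamma|\le2^{\sqrt n}$ whenever $|\Gamma|\le2^{n^{1/4}}$.

\begin{lemma}\label{l:equi}
Let $N=|\Gamma|\le2^{n^{1/4}}$, and let $f\in\Gamma^n$ be spread. Then for every $w\in\Gamma^n$,
\[
\Pr(Af=w)\le2\kappa(\Gamma)N^{-n}.
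\]
\end{lemma}

\begin{proof}
For $u\in\widehat\Gamma^n$, put
\[
\Xi_{ij}=u_i(f_j)+u_j(f_i),\qquad E_i=\sum_{j\ne i}\|\Xi_{ij}\|^2 .
\]
Fourier inversion and the inequality $|\cos\pi t|\le\exp(-2\|t\|^2)$ give
\begin{equation}\label{e:fourier}
N^n\Pr(Af=w)\le\sum_u\prod_{i<j}|\cos\pi\Xi_{ij}|\le\sum_u\exp\Big(-\sum_iE_i\Big).
\end{equation}
Let $\tau=n^{2/5}$. Call an index $i$ \emph{heavy} if $E_i\ge\tau$, and \emph{light} otherwise. The vectors $u$ with more than $\delta n/2$ heavy indices contribute at most $N^n\exp(-\delta n\tau/2)=o(1)$.

Suppose that $u$ has at most $\delta n/2$ heavy indices. We claim that one of the $\kappa(\Gamma)$ maps $b$ above satisfies $u_i=b(f_i,\cdot)$ for all light $i$.

First, every nonzero character $\chi$ has $\|\chi(f_i)\|\ge1/4$ for at least $\delta n/2$ light indices. Consider the random element of $\Gamma$ that is $0$ with probability $1/2$, and is otherwise $f_i$ for a uniformly random light $i$. Its nontrivial Fourier coefficients have modulus at most $1-\delta/8$. For $k=\lceil8\delta^{-1}n^{1/4}\rceil$ we have $N(1-\delta/8)^k<1$, so a sum of $k$ independent copies takes every value. Thus each element of $\Gamma$ is a sum of at most $k$ of the light $f_i$, with repetitions allowed.

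Next, let $y\in\Z^n$ be supported on light indices, with $\sum|y_i|\le3k$ and $\sum y_if_i=0$. Put $\chi=\sum y_iu_i$. For $j$ outside the support of $y$ we have $\chi(f_j)=\sum_iy_i\Xi_{ij}$. By the triangle inequality in $\ell^2$,
\[
\sum_{j:\,y_j=0}\|\chi(f_j)\|^2\le(3k)^2\tau=o(n).
\]
Since $f$ is spread, $\chi=0$. So the light $u_i$ satisfy every relation of length at most $3k$ that holds among the light $f_i$. It follows that $f_i\mapsto u_i$ extends, through sums of at most $k$ terms, to a well-defined homomorphism $\phi:\Gamma\to\widehat\Gamma$.

Put $b(a,a')=\phi(a)(a')$. For light $i$, the character $a\mapsto b(f_i,a)+b(a,f_i)$ takes the value $\Xi_{ij}$ at $f_j$ for every light $j\ne i$. Since $E_i<\tau$, this character is zero. The light $f_i$ generate $\Gamma$, so $b(a,a')=-b(a',a)$ for all $a,a'$. This proves the claim.

Hence, for $h\le\delta n/2$, at most $\kappa(\Gamma)(nN)^h$ vectors $u$ have exactly $h$ heavy indices. The right side of \eqref{e:fourier} is therefore at most
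\[
\kappa(\Gamma)\sum_{h\ge0}\big(nN\exp(-\tau)\big)^h+o(1)\le2\kappa(\Gamma).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{p:medium}}

Condition on $x$. Apart from an event of exponentially small probability, $x$ has at least $n/3$ entries equal to $1$. By Theorem~\ref{t:struct}, it suffices to count admissible groups whose coordinate vector is spread.

Fix an abelian group $\Gamma$ of order $N\le2^{9\eta}$. Let $\Sigma$ be the subgroup of $(\Gamma\otimes\Gamma)\oplus\Gamma$ generated by the pairs $(a\otimes a,a)$. Its projection to $\Gamma\otimes\Gamma$ has order $N|{\wedge^2\Gamma}|$, by \eqref{e:sizes}. Subtracting the generator for $-a$ from the one for $a$ shows that $\Sigma$ contains $0\oplus2\Gamma$. Hence
\[
\frac{N^2\kappa(\Gamma)}{|\Gamma[2]|^2}\le|\Sigma|\le2^{2\sqrt n}.
\]

Choose $f\in\Gamma^n$ uniformly, condition on the $f_i$ with $x_i=0$, and apply Lemma~\ref{l:walk} to the others. The proportion of $f$ satisfying the last two equations of \eqref{e:three} is at most
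\[
\frac1{|\Sigma|}+2^{-n/6}\le\frac2{|\Sigma|}\le\frac{2|\Gamma[2]|^2}{N^2\kappa(\Gamma)} .
\]
By Lemma~\ref{l:equi}, the expected number of pairs $(f,T)$ satisfying \eqref{e:three} with $f$ spread is at most $4|\Gamma[2]|^2N^{-2}|{\End\Gamma}|$.

An admissible group with $\widehat\Theta\cong\Gamma$ gives $|{\Aut\Gamma}|$ such pairs, one for each isomorphism. By \eqref{e:dual}, different groups give different pairs. So the expected number of these groups is at most
\[
\frac{4|\Gamma[2]|^2}{N^2}\cdot\frac{|{\End\Gamma}|}{|{\Aut\Gamma}|}.
\]

Suppose that $\Z/p^e\Z$ occurs exactly $r_{p,e}$ times in the primary cyclic decomposition of $\Gamma$. The proportion of invertible endomorphisms is $\prod_{p,e}\prod_{i=1}^{r_{p,e}}(1-p^{-i})$. Each inner product exceeds $1/4$. Only $o(\log N)$ distinct prime powers can occur, because their product is at most $N$. Thus $|{\End\Gamma}|/|{\Aut\Gamma}|=N^{o(1)}$. There are also $N^{o(1)}$ abelian groups of order $N$. Summing over the groups allowed in the proposition gives at most
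\[
4^{\eta+1}\sum_{N\ge2^{8\eta}}N^{-3/2}=O(2^{-2\eta}),
\]
and Markov's inequality finishes the proof.\qed

\subsection{Eigenvalues in a finite field}

Let $H$ be $A$ or $S$. If $Hv=\lambda v$ over a field of odd characteristic, then
\begin{equation}\label{e:mu}
Av=\mu v+g\one,\qquad\text{where }\ (\mu,g)=
\begin{cases}
(\lambda,0)&\text{if }H=A,\\
\big(-\tfrac12\lambda,\ \tfrac12\sum_iv_i\big)&\text{if }H=S.
\end{cases}
\end{equation}

\begin{lemma}\label{l:eig}
Let $p$ be an odd prime, let $\lambda\in\overline{\F}_p$, and suppose that $q=|\F_p(\lambda)|\le2^{n^{1/4}}$. The probability that the conclusion of Theorem~\ref{t:struct} holds and $\lambda$ is an eigenvalue of $H$ modulo $p$ is at most $4/(q-1)$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the additive group of $\F_q$. If $\lambda$ is an eigenvalue, then there are at least $q-1$ eigenvectors $f\in\Gamma^n$. The subgroup generated by the entries of such an $f$ is closed under multiplication by $\lambda$, so it is all of $\Gamma$. By \eqref{e:mu}, all these eigenvectors are spread on the event in question. It is thus enough to show that the expected number of spread eigenvectors is at most $4$.

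Since $A$ is symmetric, $\sum_if_i\wedge(Af)_i=0$ in $\wedge^2\Gamma$. In both cases of \eqref{e:mu} we also have $\sum_if_i\wedge g=0$. So an eigenvector satisfies
\begin{equation}\label{e:wedge}
\sum_if_i\wedge\mu f_i=0 .
\end{equation}

The elements $a\wedge\mu a$ generate $\wedge^2\Gamma$. To see this, let $\omega:\Gamma\times\Gamma\to\T$ be alternating and biadditive, with $\omega(a,\mu a)=0$ for all $a$. Polarization gives $\omega(a,\mu a')=\omega(\mu a,a')$. As $\mu$ generates the ring $\F_q$, it follows that $\omega(a,a')=\omega(aa',1)$. So $\omega$ is both symmetric and alternating, and it vanishes because $p$ is odd.

By Lemma~\ref{l:walk} and \eqref{e:sizes}, at most $2q^n/\kappa(\Gamma)$ vectors satisfy \eqref{e:wedge}. By Lemma~\ref{l:equi}, each spread one is an eigenvector with probability at most $2\kappa(\Gamma)q^{-n}$.
\end{proof}

\section{Analyzing the large simple groups}\label{s:large}

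In this section $H$ is again $A$ or $S$. For $n/8\le m\le n$, let $A_m$ and $H_m$ be the leading $m$ by $m$ blocks of $A$ and $H$.

\subsection{A Littlewood--Offord estimate in every characteristic other than $2$}

Call $H_m$ \emph{good} if the conclusion of Theorem~\ref{t:struct} holds for $A_m$, with $m$ in place of $n$, and the characteristic polynomial of $H_m$ has no nonconstant factor over $\Q$ of degree at most $\eta$.

\begin{lemma}\label{l:good}
The matrix $H_m$ is good with probability at least $1-2^{-\eta}$.
\end{lemma}

\begin{proof}
Fix a prime $p$ between $2^{n^{1/6}}$ and $2^{n^{1/6}+1}$. Then $p^\eta\le2^{m^{1/4}}$, since $\frac16+\frac1{13}<\frac14$. A monic factor of the characteristic polynomial has integer coefficients and roots of modulus at most $n$. There are at most $n^{\eta^2}$ such polynomials of degree between $1$ and $\eta$. Fix a root of each in $\overline{\F}_p$ and apply Lemma~\ref{l:eig}. The probability that $H_m$ is not good is at most
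\[
2^{-m/5}+\frac{4n^{\eta^2}}{p-1}\le2^{-\eta},
\]
since $\frac2{13}<\frac16$.
\end{proof}

The next lemma is deterministic in $H_m$. It therefore applies to all primes at once, with no union bound.

\begin{lemma}\label{l:LO}
Let $H_m$ be good, and let $K$ be a field of characteristic other than $2$. Let $v\in K^m$ be an eigenvector of $H_m$ whose eigenvalue $\lambda$ generates a subring of $K$ with at least $2^\eta$ elements. If $\xi$ is uniform on $\{0,1\}^m$, then
\[
\max_{a\in K}\Pr(\xi\cdot v=a)\le2^{1-\eta}.
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be the additive group generated by the entries of $v$. It is nonzero and closed under multiplication by $\lambda$, so $|\Gamma|\ge2^\eta$. Also $\Gamma\cong\Z^m/R$, where $R=\{y\in\Z^m:y\cdot v=0\}$. The lattice $R$ is invariant under $H_m$.

Choose a maximal set $U$ of indices for which the $2^{|U|}$ subset sums of $(v_j)_{j\in U}$ are distinct. If $|U|\ge\eta$, we are done by conditioning on the coordinates of $\xi$ outside $U$. So assume that $|U|<\eta$.

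By maximality, for each $i\notin U$ the lattice $R$ contains a vector
\[
y^{(i)}=e_i-\sum_{j\in U}c_{ij}e_j,\qquad c_{ij}\in\{-1,0,1\},
\]
where the $e_j$ are the standard basis vectors. Let $R_k\subset R$ be generated by the vectors $H_m^ly^{(i)}$ with $0\le l\le k$. Then $\Z^m/R_0\cong\Z^U$.

If $R_k$ and $R_{k+1}$ have the same rank, then their rational span is $H_m$-invariant and has codimension less than $\eta$. This codimension must be zero, since otherwise the characteristic polynomial would have a factor of that degree. Hence the ranks increase strictly until they reach $m$, and $R_\eta$ has full rank. The images of its generators in $\Z^U$ have entries of modulus at most $\eta m^\eta$. Hadamard's inequality now gives
\[
|\Gamma|\le[\Z^m:R_\eta]\le(\eta^{3/2}m^\eta)^\eta\le2^{m^{1/4}} .
\]

In particular, $K$ has odd characteristic. Equation~\eqref{e:mu} then holds in $\Gamma^m$, and multiplication by $\mu$ is an endomorphism of $\Gamma$. As $H_m$ is good, $v$ is spread. By Fourier inversion on $\Gamma$,
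\[
\Pr(\xi\cdot v=a)\le|\Gamma|^{-1}+2^{-\delta m/2}\le2^{1-\eta}.\qedhere
\]
\end{proof}

\subsection{The sieve}

Call a pair $(p,\lambda)$ \emph{large} if $p$ is an odd prime, $\lambda\in\overline{\F}_p$ and $|\F_p(\lambda)|\ge2^\eta$. Let $X$ be independent of $H$. We take it to be uniform on $\{0,1\}^n$ if $H=A$, and uniform on $\{\pm1\}^n$ if $H=S$.

\begin{lemma}\label{l:sieve}
With probability $1-O(n^52^{-\eta})$, the following hold.
\begin{enumerate}
\item[(a)] The vector $X$ is cyclic for $H$.
\item[(b)] For no large pair $(p,\lambda)$ does $H$ have an isotropic $\lambda$-eigenvector over $\overline{\F}_p$ that is orthogonal to $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $m<n$, let $Y_m\in\Z^m$ consist of the first $m$ entries of column $m+1$ of $H$, and put $Y_n=X$. Then $Y_m$ is independent of $H_m$. For $\lambda$ in any field, let $V_m(\lambda)=\ker(H_m-\lambda I)$ and $d_m(\lambda)=\dim V_m(\lambda)$. We use three facts about symmetric matrices.

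\begin{enumerate}
\item[(F1)] The vectors of $V_{m+1}(\lambda)$ with last coordinate zero are the $(v,0)$ with $v\in V_m(\lambda)$ and $v\cdot Y_m=0$. In particular, $d_m(\lambda)\ge d_{m+1}(\lambda)-1$.

\item[(F2)] If some $v\in V_m(\lambda)$ has $v\cdot Y_m\ne0$, then $d_{m+1}(\lambda)=d_m(\lambda)-1$. Indeed, if $(w,t)\in V_{m+1}(\lambda)$, then $(H_m-\lambda I)w+tY_m=0$. Taking the inner product with $v$ gives $t=0$, and (F1) applies.

\item[(F3)] If $V_m(\lambda)$ contains a nonzero isotropic vector $v$, then $\lambda$ is a multiple root of the characteristic polynomial of $H_m$. Indeed, for a simple root the image of $H_m-\lambda I$ equals $v^\perp$ and does not contain $v$.
\end{enumerate}

\noindent\emph{Test vectors.}
Let $m_0=\lceil n/8\rceil$. For each $m_0\le m\le n$, choose the following vectors as a function of $H_m$.
\begin{itemize}
\item Choose one real eigenvector for each real eigenvalue.
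\item If $H_m$ has simple real spectrum, consider each large pair $(p,\lambda)$ for which $\lambda$ is a multiple root of the characteristic polynomial modulo $p$. Choose one nonzero vector of $V_m(\lambda)$. If $V_m(\lambda)$ has at most two isotropic lines, also choose a nonzero vector on each of them.
\end{itemize}
In the second item, $p$ divides the discriminant of the characteristic polynomial. This is a nonzero integer of modulus at most $(2n)^{n^2}$, so it has at most $n^2\log_2(2n)$ prime divisors. Thus there are $O(n^4)$ test vectors for each $m$.

By Lemmas~\ref{l:good} and~\ref{l:LO}, with probability $1-O(n^52^{-\eta})$ there is no $m$ for which $Y_m$ is orthogonal to a test vector of $H_m$. We assume this from now on. The rest of the proof is deterministic.

\medskip\noindent\emph{Characteristic zero.}
We first show that the spectrum is simple (compare \cite{TVs}). Suppose that $\lambda$ is real, $m>m_0$ and $d_m(\lambda)\ge2$. By (F1) we have $d_{m-1}(\lambda)\ge1$, and then (F2) gives $d_{m-1}(\lambda)=d_m(\lambda)+1$. Iterating, we get
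\[
m_0\ge d_{m_0}(\lambda)\ge2+m-m_0 .
\]
So $H_m$ has simple spectrum for all $m\ge m_1:=2m_0$. In particular $H$ has simple spectrum, and $X$ is orthogonal to none of its real eigenvectors. This proves (a).

\medskip\noindent\emph{Large pairs.}
Fix a large pair $(p,\lambda)$. If $m>m_1$ and $d_m(\lambda)\ge3$, then $d_{m-1}(\lambda)\ge2$ by (F1). So $\lambda$ is a multiple root for $H_{m-1}$, and (F2) gives $d_{m-1}(\lambda)=d_m(\lambda)+1$. Iterating as before gives $m_1\ge3+m-m_1$. Since $2m_1\le n/2+4$, we conclude that
\[
d_{n-1}(\lambda)\le2\qquad\text{and}\qquad d_n(\lambda)\le2 .
\]

We claim that $V_n(\lambda)$ has at most two isotropic lines. This is clear unless $d_n(\lambda)=2$, so assume that this is the case. By (F1), $V_n(\lambda)$ contains a nonzero vector $(v,0)$ with $v\in V_{n-1}(\lambda)$. If $v$ were isotropic, then $\lambda$ would be a multiple root for $H_{n-1}$, by (F3). Then (F2) would give $d_{n-1}(\lambda)=3$, which is impossible. So the quadratic form $w\mapsto w\cdot w$ is not identically zero on the plane $V_n(\lambda)$, and the claim follows.

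By (F3) and the claim, every isotropic $\lambda$-eigenvector of $H$ is a multiple of a test vector of $H_n$. It is therefore not orthogonal to $Y_n=X$. This proves (b).
\end{proof}

\subsection{Proof of Proposition~\ref{p:large}}

Suppose that $\Theta$ is a simple admissible group of odd order at least $2^\eta$. Then $p\Theta=0$ for an odd prime $p$, and
\[
V=\{p\tilde\theta\bmod p:\theta\in\Theta\}
\]
is a subspace of $\F_p^n$ on which $A$ acts irreducibly. By admissibility, $V$ is orthogonal to itself and to $x$. Hence $V\otimes\overline{\F}_p$ contains an isotropic eigenvector $v$ of $A$ with $v\cdot x=0$. Its eigenvalue $\lambda$ has $|\F_p(\lambda)|=|\Theta|$, so $(p,\lambda)$ is large.

If $x$ is uniform on $\{0,1\}^n$, the proposition now follows from Lemma~\ref{l:sieve} with $H=A$ and $X=x$.

Suppose that $x=\one$. Then $Jv=0$, so $Sv=-2\lambda v$, and the pair $(p,-2\lambda)$ is large. Let $X$ be a uniform sign vector independent of $S$, and let $D$ be the diagonal matrix with diagonal $X$. For every fixed $X$, the matrix $DSD$ has the same law as $S$. Hence $(DSD,X)$ has the same law as $(S,X)$, and Lemma~\ref{l:sieve} applies to it. We have
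\[
(DSD)(Dv)=-2\lambda\,Dv,\qquad Dv\cdot Dv=v\cdot v=0,\qquad Dv\cdot X=v\cdot\one=0 .
\]
So the existence of $\Theta$ contradicts conclusion (b) of Lemma~\ref{l:sieve} for $(DSD,X)$. Conclusion (a) says that $X=D\one$ is cyclic for $DSD$. Equivalently, $\one$ is cyclic for $S$, and hence for $A$.\qed

\appendix

\section{Two elementary counts}

\subsection{Sums of values of a quadratic map}

\begin{lemma}\label{l:walk}
Let $\Gamma$ and $\Sigma$ be finite abelian groups. Let $\Psi:\Gamma\to\Sigma$ be a map whose values generate $\Sigma$, and suppose that $\Psi(a+a')-\Psi(a)-\Psi(a')$ is biadditive in $(a,a')$. If $a_1,\dots,a_k$ are independent and uniform on $\Gamma$, then $\sum_i\Psi(a_i)$ takes each value with probability at most $|\Sigma|^{-1}+2^{-k/2}$.
\end{lemma}

\begin{proof}
Let $\psi$ be the composition of $\Psi$ with a nonzero character of $\Sigma$. It is not identically zero. Put $b(a,h)=\psi(a+h)-\psi(a)-\psi(h)$. If $b=0$, then $\psi$ is a nonzero character, and $\E\,e(\psi(a))=0$. Otherwise the $h$ with $b(\cdot,h)=0$ form a proper subgroup, and so
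\[
|\E_a\,e(\psi(a))|^2=\E_h\Big[e(\psi(h))\,\E_a\,e(b(a,h))\Big]\le\frac12 .
\]
Now apply Fourier inversion on $\Sigma$.
\end{proof}

\subsection{Invariant doubly even codes: proof of Proposition~\ref{p:two}}

A subspace of $\F_2^n$ is \emph{doubly even} if the weight $\wt(y)$ of each of its vectors is divisible by $4$. Such a subspace is orthogonal to itself, so its dimension is at most $n/2$.

Let $\Theta$ be admissible, and put $V=\{2\tilde\theta\bmod2:\theta\in\Theta[2]\}$. This is an $A$-invariant subspace of $\F_2^n$ with $|V|=|\Theta[2]|$. The integer vector $2\tilde\theta$ has squared length divisible by $4$, so $V$ is doubly even. It suffices to show that, for $1\le d\le n/2$, the expected number of $A$-invariant doubly even subspaces of dimension $d$ is $O(2^{-d})$. We can then sum over $d>\eta$.

Fix a doubly even subspace $V$ of dimension $d$. It is invariant exactly when $w^TAv=0$ for all $v\in V$ and $w\in V^\perp$. Modulo $2$, the matrix $A$ is a fixed diagonal matrix plus a uniformly random alternating form. Using a basis adapted to $V\subset V^\perp$, we get
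\begin{equation}\label{e:inv}
\Pr(AV\subset V)\le2^{-d(n-2d)-\binom d2}.
\end{equation}

To count the subspaces, let $C$ be doubly even of dimension $j\le n/2-1$. The number of vectors in $C^\perp$ with weight divisible by $4$ is
\[
\frac14\sum_{k=0}^3\ \sum_{y\in C^\perp}i^{\,k\wt(y)} .
\]
The inner sum is $2^{n-j}$ for $k=0$. For $k=2$ it is $2^{n-j}$ if $\one\in C$, and zero otherwise. For $k=1$, Poisson summation shows that it equals
\[
\frac1{|C|}\sum_{c\in C}(1+i)^{n-\wt(c)}(1-i)^{\wt(c)},
\]
which has modulus at most $2^{n/2}$. The term $k=3$ is the conjugate of this one. So the number of vectors is at most $2^{n-j-2}(1+2^{j+1-n/2})$ if $\one\notin C$, and at most twice that if $\one\in C$. The product of the factors $1+2^{j+1-n/2}$ over $0\le j\le n/2-1$ is bounded.

We now choose a basis one vector at a time. A subspace of dimension $d$ has at least $2^{d^2}/4$ ordered bases. So the number of doubly even subspaces of dimension $d$ that do not contain $\one$ is
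\begin{equation}\label{e:codes}
O\Big(2^{\,dn-\binom d2-2d-d^2}\Big).
\end{equation}
A subspace containing $\one$ has at least $2^{d(d-1)}/4$ ordered bases beginning with $\one$. The number of doubly even subspaces of this kind is therefore
\[
O\Big(2^{(d-1)(n-1)-\binom d2-d(d-1)}\Big).
\]
This exponent exceeds the one in \eqref{e:codes} by $2d+1-n\le1$, so \eqref{e:codes} bounds the total number. The product of \eqref{e:inv} and \eqref{e:codes} is $O(2^{-d})$, as required.\qed

\end{document}
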